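\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\eps}{\epsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\Pp}{P_{W^\perp}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\relu}{ReLU}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\score}{score}

\title{Learning ReLU networks to any accuracy\\ in fixed-parameter polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how to learn a bias-free ReLU network with $S$ neurons, of any depth and with weights of any sign, from its values at Gaussian inputs in $\R^d$. Earlier algorithms take time exponential in $1/\eps$, where $\eps$ is the error, or else polynomial time with an exponent that grows with $S$. We show that neither cost is needed: $f(S)\cdot d/\eps^{O(1)}$ samples and $f(S)\cdot d^3/\eps^{O(1)}$ time suffice, where the exponent of $\eps$ is an absolute constant and $f(S)=2^{2^{O(S)}}$. We assume no separation between the neurons and no bound on any condition number.

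We also show that once biases are allowed, no statistical query algorithm has a guarantee of this form, for any $f$, even with one hidden layer.
\end{abstract}

\section{Introduction}

When learning a neural network, one observes independent pairs $(x,F(x))$, where $x\sim\N(0,I_d)$ and $F$ is unknown, and looks for a function $\wt F$ that predicts $F$ on a fresh input. We measure error in the norm
\[
\|f\|_\gamma^2=\E_{x\sim\N(0,I_d)} f(x)^2 .
\]
Given an upper bound $\Lambda$ on the Lipschitz constant of $F$, we want
\begin{equation}\label{eq:goal}
\|\wt F-F\|_\gamma\le\eps\Lambda
\end{equation}
using few samples and little time. A \emph{ReLU network} is a function
\[
F(x)=a\cdot\relu(A_D\relu(\cdots\relu(A_1x)\cdots)),
\]
where $\relu(u)=\max(u,0)$ acts on each coordinate. Its \emph{size} $S$ is the total number of rows of $A_1,\dots,A_D$. As in~\cite{CKM21,DK24}, the neurons have no biases.

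Two kinds of guarantee are known. Chen, Klivans and Meka~\cite{CKM21} learn networks of any depth, with suitably normalized weights, in time $\poly(d)\cdot2^{\poly(S/\eps)}$. The exponent of $d$ is fixed, but the time is exponential in $1/\eps$. For one hidden layer, Diakonikolas and Kane~\cite{DK24} achieve time $(dS/\eps)^{O(S)}$. This is polynomial in $1/\eps$, but the exponent grows with the network.

Cancellation is an obstacle for both methods. A cluster of $r$ neurons within angle $\theta$ of each other can cancel outside a thin region. What remains can have norm about $\theta^{3/2}$, while its low-degree moments are only $\theta^{\Omega(r)}$. One can exclude such networks by assuming a gap between the neurons. Without a gap, can we learn in time $f(S)\cdot\poly(d,1/\eps)$ for some function $f$? To our knowledge this has been open even for one hidden layer.

Fourier-sparse interpolation has a similar obstacle, because nearby frequencies can cancel. There, Chen, Kane, Price and Song~\cite{CKPS16} removed the gap assumption by showing that a $k$-sparse signal obeys a recurrence whose length and coefficients are bounded in terms of $k$ alone. We prove a loosely analogous inequality for networks, with dilations in place of time shifts, and obtain a positive answer at every depth.

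\begin{theorem}\label{thm:main}
Let $F:\R^d\to\R$ be a $\Lambda$-Lipschitz ReLU network of size at most $S$. Given $S$, $\Lambda$, $\eps\in(0,1)$ and independent Gaussian samples $(x,F(x))$, we can output a piecewise linear function $\wt F$ that satisfies~\eqref{eq:goal} with probability at least $99/100$. The algorithm uses $2^{2^{O(S)}}d/\eps^{O(1)}$ samples and $2^{2^{O(S)}}d^3/\eps^{O(1)}$ time. All hidden constants are absolute.
\end{theorem}

The bounds do not depend on the magnitudes of the individual weights. The proof uses only the piecewise linear structure in Definition~\ref{def:conic}, so it also covers leaky ReLUs and maxima of $S$ linear functions.

The price is a doubly exponential factor in $S$. Our bound improves on~\cite{CKM21} when $\eps\le2^{-CS}$ and on~\cite{DK24} when $d/\eps\ge2^{2^{CS}}$ and $S\ge C$, for a large constant $C$. We do not know whether a factor $2^{\poly(S)}$ is possible. We also use noiseless labels, and $\wt F$ need not be a network.

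The algorithm relies on the identity $F(tx)=tF(x)$ for $t>0$, which biases destroy. Our second result shows that biases change the answer for statistical query (SQ) algorithms.

\begin{theorem}\label{thm:lower}
For every positive integer $C$ there is an $S$ such that the following holds for all large $d$. Suppose an SQ algorithm learns every $1$-Lipschitz function $\sum_{i\le S}a_i\relu(v_i\cdot x+b_i)$ to error $\eps=d^{-2}$ with probability at least $2/3$. Then it makes at least $d^C$ queries, or a query of tolerance at most $d^{-C}$.
\end{theorem}

\subsection{Related work}

\paragraph{Deep networks.}
The algorithm of~\cite{CKM21} builds on~\cite{CM20}. It finds the relevant directions one at a time, from second moments of samples that pass a filter. We use the same outline. Their filter keeps samples far out in the Gaussian tail, which is the source of the factor $2^{\poly(1/\eps)}$. In~\cite{DIKR25} the time $\poly(d)2^{\poly(k/\eps)}$ is obtained for every positively homogeneous $1$-Lipschitz function of $k$ directions. The paper~\cite{DLB25} determines the dependence on $d$ for recovering the directions of a fixed link function, with constants that depend on that function. Our constants are uniform over all networks of size $S$.

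\paragraph{One hidden layer.}
For output weights of arbitrary sign, \cite{CDG23} gave an algorithm that is polynomial for each fixed $S$. The exponent was lowered to $O(S^2)$ in~\cite{CN24} and to $O(S)$ in~\cite{DK24}. These methods correlate the label with polynomials in $x$, and correlational queries require $d^{\Omega(S)}$ time~\cite{DKKZ20}; see also~\cite{GGJ20}. For positive output weights, time $\poly(d,S)2^{\poly(1/\eps)}$ was obtained in~\cite{DK25}, and fully polynomial time recently in~\cite{DDWZ26,Z26}. Positivity excludes the cancellations that we have to handle.

\paragraph{Hardness.}
The cryptographic lower bounds of~\cite{CGKM22,LZZ24} suggest that some superpolynomial dependence on $S$ is needed, although their models allow biases and, in the second case, noise. Theorem~\ref{thm:lower} concerns networks of constant size. It uses the hidden-direction method of~\cite{DKS17}, in a setting with singular conditional distributions as in~\cite{DKRS23}.

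\subsection{Our techniques}

The network depends only on a subspace $V$ of dimension at most $S$. We maintain a small subspace $W$, write $x=x_W+z$ with $z\perp W$, and look for a direction in which $F$ still depends on $z$.

\paragraph{Dilating the unknown directions.}
By homogeneity, stretching $z$ by a factor $t$ is equivalent to shrinking $x_W$ by $t$. We can simulate the latter with Gaussian weights, as in the localization of~\cite{DKS18}, at a cost of $t^{\dim W}$. If the law of $(x_W,F(x_W+tz))$ changes with $t$, then a weighted second moment matrix of $z$ has nonzero trace, and its top eigenvector gives a new direction. We can afford only values of $t$ bounded in terms of $S$. So we need the law to change on such a range, however the neurons are arranged.

\paragraph{A recurrence without a gap.}
Suppose first that only one direction is missing. Given $x_W$, the density of the label at $y$ has the form
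\[
\frac1t\sum_c a_c\,e^{-\xi_c^2/(2t^2)},
\]
where the $\xi_c$ are the preimages of $y$. The sum is a sparse exponential sum in the variable $t^{-2}$, with no gap between its exponents. In~\cite[Claim 5.2]{CKPS16}, oscillating sums of this kind are controlled through a linear relation with bounded coefficients, found by the pigeonhole principle. We want a relation across scales that a nonzero constant cannot satisfy.

When several directions are missing, the preimages are polyhedra and there is a continuum of exponents. We prove an inequality that covers this case too. Each polyhedron contributes most at one scale, and by pigeonhole some scale $t$ is far from all of these. The density at $t$ is then at most a tenth of the sum of the densities at two other scales.

\paragraph{Finding a filter.}
A grid search for a filter in dimension $\dim W+1$ would cost $\eps^{-\Omega(S)}$. We instead keep a list of the linear pieces found so far, and sample from the points that they do not explain. If a noticeable fraction of these points come from a piece that nearly lies in $W$, we find that piece by interpolating a few of them, as in RANSAC~\cite{FB81}. Otherwise, the simplex spanned by a few of them is a good filter. In both cases the chance of success depends only on $S$.

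\paragraph{Controlling the dimension.}
Each direction is found with some error. If we insisted that $W$ stay close to a subspace of $V$, these errors could compound over $S$ steps. We let $W$ grow to dimension $3S+1$ and measure progress by a ratio of Gram determinants. Such ratios are also how~\cite[Section 8]{CKPS16} compares nearly degenerate subspaces.

\subsection{Organization}
Section~\ref{sec:sketch} states the main steps and derives Theorem~\ref{thm:main} from them. Section~\ref{sec:prelim} collects standard tools. We prove the recurrence in Section~\ref{sec:recurrence} and define the filters in Section~\ref{sec:filter}. Section~\ref{sec:pieces} recovers the linear pieces, and Section~\ref{sec:function} assembles them. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}. Three short proofs and the pseudocode are in the appendices.

\section{Proof Sketch}\label{sec:sketch}

We divide the labels by $\Lambda$, so from now on $F$ is $1$-Lipschitz. We use the following structure.

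\begin{definition}\label{def:conic}
A continuous function $F:\R^d\to\R$ is \emph{$S$-conic} if there are a subspace $V$ with $\dim V\le S$ and at most $2^S$ closed cones $C_c$, called \emph{cells}, with the following properties. The cells cover $\R^d$ and have nonempty, disjoint interiors. Each is defined by at most $S$ inequalities $a\cdot x\ge0$ with $a\in V$. On $C_c$ we have $F(x)=u_c\cdot x$ for some $u_c\in V$.
\end{definition}

A network of size $S$ is $S$-conic. Indeed, let $V$ be the row space of $A_1$. Once we fix which neurons have positive input, each of those inputs is a linear function of $x$ with gradient in $V$. The cells are the closures of the activation patterns of positive measure. Every $S$-conic function satisfies $F(tx)=tF(x)$ for $t>0$ and depends only on the projection of $x$ to $V$. The Lipschitz bound gives $\|u_c\|\le1$. Throughout, we set
\[
N=2^S,\qquad G=2^{S+4},\qquad K=G^{2N+2}.
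\]

Fix a subspace $W$, let $\Pp$ be the orthogonal projection onto its complement, and write a standard Gaussian as $x=x_W+z$. For a bounded measurable $T:W\times\R\to\R$ and $t\ge1$, define
\[
\nu_{c,t}(T)=\E\big[\mathbf 1\{x_W+tz\in C_c\}\,T(x_W,F(x_W+tz))\big],\qquad \nu_t=\sum_c\nu_{c,t}.
\]
The first step says that cells on which $F$ depends on $z$ cannot together be invariant under dilation.

\begin{lemma}\label{lem:recurrence}
Let $\mathcal S$ be a set of cells with $\Pp u_c\ne0$, and let $\mu_t=\sum_{c\in\mathcal S}\nu_{c,t}$. Then $W\times\R$ is covered by at most $(N+1)2^{(5S+1)N}$ convex sets $\Pi$ with the following property. For every bounded measurable $T\ge0$ that vanishes outside $\Pi$, some $s\in\{2,4,8,\dots,K\}$ satisfies
\[
|\mu_s(T)-\mu_1(T)|\ge\tfrac12\mu_1(T).
\]
\end{lemma}

The second step uses this lemma to find linear functions that explain nearly all labels. For a finite list $L\subset\R^d$ and a parameter $\tau>0$, the \emph{unexplained} points are
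\[
\Omega_L=\{x:\ |F(x)-\ell\cdot x|>\tau|x_1|\text{ for every }\ell\in L\}.
\]
The factor $|x_1|$ makes this set invariant under positive scaling.

\begin{theorem}\label{thm:pieces}
Let $F$ be $S$-conic and $1$-Lipschitz, and let $\tau,\alpha_0\in(0,1/4)$. With probability at least $0.997$, Procedure \textsc{FindPieces} returns a subspace $W$ of dimension at most $4S$ and a list $L\subset W$ of at most $N$ vectors of norm at most $2$, such that $\Pr[\Omega_L]\le3\alpha_0$. It uses $Md$ samples and $Md^3$ time, where $M=2^{2^{O(S)}}(\tau\alpha_0)^{-O(1)}$.
\end{theorem}

It remains to decide which member of $L$ to use at a new point. Because $F$ is continuous, it can pass between two well separated linear functions only through unexplained points. The Poincar\'e inequality makes this quantitative.

\begin{lemma}\label{lem:function}
Set $\eta=\eps/(5N)$, $q_0=\eps^4/(10^4S^2)$, $\alpha_0=q_0\eta^2/300$ and $\tau=\eta\alpha_0$. Given $W$ and $L$ as in Theorem~\ref{thm:pieces}, we can find $\wt F$ with $\|\wt F-F\|_\gamma\le\eps$ with probability at least $0.999$. This takes $2^{O(S^2)}\eps^{-8}$ samples and $2^{O(S^2)}d/\eps^{O(1)}$ time.
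\end{lemma}

Theorem~\ref{thm:main} follows by applying Theorem~\ref{thm:pieces} with these values of $\tau$ and $\alpha_0$, and then Lemma~\ref{lem:function}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $\|\cdot\|$ for the Euclidean norm of a vector and the operator norm of a matrix, and $P_U$ for the orthogonal projection onto $U$. Probabilities are over $x\sim\N(0,I_d)$ unless stated otherwise. Running times count operations on real numbers, with $O(d^3)$ charged for a symmetric eigendecomposition.

\subsection{Tools and inequalities}

We use three published facts about log-concave distributions.

\begin{fact}[\cite{P73}]\label{fac:prekopa}
The image of a log-concave density under a surjective linear map is a log-concave density.
\end{fact}

\begin{fact}[{\cite[Theorem 5.14]{LV07}}]\label{fac:lv}
A log-concave density on $\R^n$ with mean zero and identity covariance is at least $2^{-8n}$ on the ball of radius $1/9$ about the origin.
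\end{fact}

\begin{fact}[\cite{BL76}]\label{fac:poincare}
If $x$ is a standard Gaussian conditioned on a nonempty open convex set, then $\mathrm{Var}[f(x)]\le\E\|\nabla f(x)\|^2$ for every Lipschitz $f$.
\end{fact}

The next three statements are elementary, and are proved in Appendix~\ref{sec:proofs}.

\begin{claim}\label{cla:ratio}
For $u,u'\in\R^d$ with $u'\ne0$, we have $\Pr[|u\cdot x|\ge|u'\cdot x|]\le\|u\|/\|u'\|$.
\end{claim}

\begin{claim}\label{cla:projection}
If a polyhedron is defined by $r$ linear inequalities, then its projection to any subset of the coordinates is defined by at most $2^r$ linear inequalities.
\end{claim}

\begin{claim}\label{cla:simplex}
There is an absolute constant $C_0$ such that the following holds with $\kappa=2^{-C_0S^3}$. For any log-concave density on $\R^n$ with $n\le4S+1$, with probability at least $\kappa$, the simplex spanned by $n+1$ independent samples has mass at least $\kappa$.
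\end{claim}

\section{Bounding the Density at One Scale in Terms of Two Others}\label{sec:recurrence}

Here we prove Lemma~\ref{lem:recurrence}, first treating one cell and then all cells together.

\subsection{A single convex set}

Let $\varphi_t$ be the density of $\N(0,t^2I_k)$, where $1\le k\le S$. Integrals over a subset of a hyperplane use $(k-1)$-dimensional volume, which is counting measure when $k=1$.

\begin{claim}\label{cla:oneset}
Let $P$ be a closed convex subset of an affine hyperplane in $\R^k$.
\begin{enumerate}
\item[(I)] If some point of $P$ has norm at most $t/G$, then $\int_P\varphi_t\le\frac1{10}\int_P\varphi_{2t/G}$.
\item[(II)] If every point of $P$ has norm at least $tG/\sqrt S$, then $\int_P\varphi_t\le\frac1{10}\int_P\varphi_{2t}$.
\end{enumerate}
\end{claim}

\begin{proof}
For (I), let $\xi_0$ be such a point and let $s=2t/G$. By convexity, the map $\xi\mapsto\xi'=\xi_0+(\xi-\xi_0)/G$ sends $P$ into $P$. It multiplies volume by $G^{-(k-1)}$. Since $\|\xi'\|\le(t+\|\xi\|)/G$,
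\[
\frac{\|\xi'\|^2}{s^2}\le\frac14\Big(1+\frac{\|\xi\|}t\Big)^2\le\frac12+\frac{\|\xi\|^2}{t^2}.
\]
Hence $\varphi_s(\xi')\ge(G/2)^ke^{-1/4}\varphi_t(\xi)$, and
\[
\int_P\varphi_s\ge G^{-(k-1)}(G/2)^ke^{-1/4}\int_P\varphi_t\ge16e^{-1/4}\int_P\varphi_t\ge10\int_P\varphi_t .
\]
For (II), every $\xi\in P$ satisfies
\[
\frac{\varphi_t(\xi)}{\varphi_{2t}(\xi)}=2^ke^{-3\|\xi\|^2/(8t^2)}\le2^Se^{-3G^2/(8S)}\le\frac1{10}.\qedhere
\]
\end{proof}

\subsection{A scale that works for every cell}

\begin{proof}[Proof of Lemma~\ref{lem:recurrence}]
We may assume that $\mathcal S$ is nonempty. Let $Z=\Pp V$ and $k=\dim Z$, so that $1\le k\le S$. Identify $Z$ with $\R^k$ by an orthonormal basis. For $w\in W$ and $\xi\in W^\perp$, the cells containing $w+\xi$ and the value $F(w+\xi)$ depend on $\xi$ only through $P_Z\xi$. For $c\in\mathcal S$ and $p=(w,y)$, define the fiber
\[
P_c(p)=\{\xi\in Z:\ w+\xi\in C_c,\ u_c\cdot(w+\xi)=y\}.
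\]
This is a closed convex subset of a hyperplane. By Fubini's theorem,
\begin{equation}\label{eq:fiber}
\nu_{c,t}(T)=\frac1{\|\Pp u_c\|}\E_{x_W}\int_\R T(x_W,y)\Big(\int_{P_c(x_W,y)}\varphi_t\Big)\mathrm dy.
\end{equation}

Let $E_c(r)$ be the set of $p$ for which $P_c(p)$ meets the cube $[-r/\sqrt k,r/\sqrt k]^k$. It increases with $r$. It is the projection of a polyhedron in the variables $(w,y,\xi)$ with at most $S+2+2S\le5S$ inequalities. By Claim~\ref{cla:projection}, it is defined by at most $2^{5S}$ inequalities.

We build a set $\Pi$ as follows. Choose $j\in\{1,\dots,N+1\}$. For each $c\in\mathcal S$, choose either the set $E_c(G^{2j-2})$, or the set of points violating one specified inequality of $E_c(G^{2j})$. Let $\Pi$ be the intersection of the chosen sets. It is convex, and there are at most $(N+1)(1+2^{5S})^N\le(N+1)2^{(5S+1)N}$ choices.

These sets cover $W\times\R$. Indeed, for a fixed $p$ and each $c$, at most one $j$ has $p\in E_c(G^{2j})\setminus E_c(G^{2j-2})$. There are at most $N$ cells and $N+1$ values of $j$, so for some $j$ this happens for no $c$.

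Now fix $\Pi$ and let $t=G^{2j-1}$. For $p\in\Pi$ and $c\in\mathcal S$, either $p\in E_c(t/G)$ or $p\notin E_c(tG)$. In the first case $P_c(p)$ has a point of norm at most $t/G$. In the second, all its points have norm at least $tG/\sqrt S$. Applying Claim~\ref{cla:oneset} inside~\eqref{eq:fiber} and summing over $c$ gives the recurrence
\begin{equation}\label{eq:recurrence}
\mu_t(T)\le\tfrac1{10}\big(\mu_{2t/G}(T)+\mu_{2t}(T)\big).
\end{equation}
The three scales are powers of two between $2$ and $K$. If all three values differed from $\mu_1(T)$ by less than $\mu_1(T)/2$, then~\eqref{eq:recurrence} would give $\frac12\mu_1(T)<\frac3{10}\mu_1(T)$, which is impossible.
\end{proof}

\section{Filter Functions and Moment Matrices}\label{sec:filter}

Let $m=\dim W\le4S$, and let $\zeta>0$ be a smoothing parameter.

\begin{definition}\label{def:filter}
For a simplex $\Delta\subset W\times\R$, let $\Delta_w=\{y:(w,y)\in\Delta\}$, and define
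\[
T_\Delta(w,y)=\min\{1,\ \mathrm{dist}(y,\R\setminus\Delta_w)/\zeta\},\qquad
\omega_t(w)=t^me^{-(t^2-1)\|w\|^2/2}.
\]
For $2\le s\le K$, let $\ln t$ be uniform in $[0,\ln s]$ and independent of $x$, and define
\[
A(\Delta,s)=\E\big[\omega_t(x_W)\,T_\Delta(tx_W,tF(x))\,(zz^\top-\Pp)\big].
\]
\end{definition}

The filter $T_\Delta$ takes values in $[0,1]$, vanishes outside $\Delta$, and is $(1/\zeta)$-Lipschitz in $y$.

\begin{lemma}\label{lem:matrix}
The matrix $A=A(\Delta,s)$ has the following properties.
\begin{description}
\item[Property I:] $\tr A=(\nu_s(T_\Delta)-\nu_1(T_\Delta))/\ln s$.
\item[Property II:] For every unit $e\in W^\perp$, we have $Ae=\Pp v$ for some $v\in V$ with $\|v\|\le K/\zeta$. In particular, $A$ has rank at most $S$.
\item[Property III:] For $\delta,p\in(0,1)$, the empirical average $\wh A$ over $O(K^{8S}\delta^{-2}(d+\log(1/p)))$ samples satisfies $\|\wh A-A\|\le\delta$ with probability at least $1-p$.
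\end{description}
\end{lemma}

\begin{proof}
The weight $\omega_t$ is the density of $\N(0,t^{-2}I_m)$ relative to $\N(0,I_m)$. Since $tF(x)=F(tx_W+tz)$, a change of variables gives $A=\E_tA_t$, where
\[
A_t=\E\big[T_\Delta(x_W,F(x_W+tz))(zz^\top-\Pp)\big].
\]
Differentiating the density of $tz$ with respect to $t$ gives
\[
t\frac{\mathrm d}{\mathrm dt}\nu_t(T_\Delta)=\E\big[T_\Delta(x_W,F(x_W+tz))(\|z\|^2-(d-m))\big]=\tr A_t .
\]
Averaging over $\ln t$ proves Property I.

For Property II, fix $x_W$ and $t$. The function $g(v)=T_\Delta(x_W,F(x_W+tv))$ on $V$ is $(K/\zeta)$-Lipschitz, and the filter in $A_t$ equals $g(P_Vz)$. If $g$ is smooth, Gaussian integration by parts gives
\[
\E_z\big[g(P_Vz)((z\cdot e)z-e)\big]=\Pp\E_z\big[(z\cdot e)\nabla g(P_Vz)\big].
\]
This lies in the compact convex set $\{\Pp v:v\in V,\|v\|\le K/\zeta\}$. In general $g$ is a uniform limit of smooth functions with the same Lipschitz bound, so the left side still lies in this set. So does its average over $x_W$ and $t$. The rank bound follows because $A$ vanishes on $W$.

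For Property III, note that $0\le\omega_tT_\Delta\le K^{4S}$. For each unit $e\in W^\perp$, the variable $\omega_tT_\Delta\cdot((e\cdot z)^2-1)$ therefore has subexponential norm $O(K^{4S})$. Apply Bernstein's inequality with accuracy $\delta/2$, and take a union bound over a $(1/4)$-net of the unit sphere of size at most $9^d$; see~\cite[Sections 2.8 and 4.4]{V18}.
\end{proof}

\section{Piece Recovery}\label{sec:pieces}

\subsection{Overview}

We now prove Theorem~\ref{thm:pieces}. With $\kappa$ from Claim~\ref{cla:simplex}, we first set two parameters that depend only on $S$:
\[
\Gamma=N\cdot2^N\cdot(N+1)2^{(5S+1)N},\qquad\beta=\frac\kappa{16\,\Gamma NK^{4S}}.
\]
We then set
\[
b=\beta\alpha_0,\quad\rho=\frac{\tau b^2}{32N^2},\quad\sigma=\frac{\rho b^3}{68(4S)^3},\quad\zeta=\sigma b,\quad R=\frac K{\zeta b},\quad\delta=\frac bR.
\]
Each of these and its inverse is at most $2^{2^{O(S)}}(\tau\alpha_0)^{-O(1)}$.

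Procedure \textsc{FindPieces} starts with $W=\mathrm{span}(e_1)$ and $L=\emptyset$, and works in rounds. In a given round we write $m=\dim W$, $\Omega=\Omega_L$ and $\alpha=\Pr[\Omega]$. The procedure estimates $\alpha$ and stops if the estimate is at most $2\alpha_0$. Otherwise it makes up to
\[
Q=\big\lceil\beta^{-4S-2}\ln(1000(N+3S+1))\big\rceil
\]
independent trials. A trial draws $m+2$ samples conditioned on $\Omega$, and tries two updates.
\begin{enumerate}
\item Let $\ell\in W$ satisfy $\ell\cdot x=F(x)$ on the first $m$ samples; it is almost surely unique. Estimate
\[
\score(\ell)=\Pr\big[x\in\Omega,\ |F(x)-\ell\cdot x|\le\rho|x_1|\big].
\]
If the estimate is at least $b/2$, add $\ell$ to $L$.
\item Let $\Delta$ be the convex hull of the $m+2$ points $(x_W,F(x))$. Estimate $A(\Delta,s)$ for $s=2,4,8,\dots,K$. If an estimate has an eigenvalue of absolute value at least $b$, add a corresponding eigenvector to $W$.
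\end{enumerate}
The first update ends the round. All estimates use fresh samples. Until Section~\ref{sec:complexity} we assume that they are \emph{accurate}: $\alpha$ is estimated within $\alpha_0$, scores within $b/4$, and matrices within $\delta$. In particular, $\alpha\ge\alpha_0$ in every round that does not stop.

We show that there can be only a few updates, and then that each trial has a good chance of making one.

\subsection{Bounding the number of updates}

\begin{lemma}\label{lem:fewpieces}
At most $N$ vectors are added to $L$, and each has norm at most $2$.
\end{lemma}

\begin{proof}
An accepted $\ell$ has score at least $b/4$, so some cell $c$ contributes at least $b/(4N)$ to the score. Thus $\Pr[C_c\cap\Omega]\ge b/(4N)$. Also $\Pr[|(u_c-\ell)\cdot x|\le\rho|x_1|]\ge b/(4N)$, so Claim~\ref{cla:ratio} gives $\|u_c-\ell\|\le4N\rho/b\le1$. This proves the norm bound. After $\ell$ is added, the same claim gives
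\[
\Pr[C_c\cap\Omega]\le\Pr[|(u_c-\ell)\cdot x|>\tau|x_1|]\le\frac{4N\rho}{b\tau}=\frac b{8N}.
\]
The set $\Omega$ only shrinks, so the cell $c$ can never play this role again.
\end{proof}

\begin{lemma}\label{lem:fewdirections}
At most $3S$ directions are added to $W$.
\end{lemma}

\begin{proof}
Let $k=\dim V$ and $\lambda=R^{-2}\le1/16$. Let $B:V\to\R^d$ be the restriction of $\Pp$, and define the regularized Gram determinant
\[
\Phi(W)=\det(\lambda^2I+B^\top B),\qquad\text{so that}\qquad\lambda^{2k}\le\Phi(W)\le2^k.
\]
Suppose we add a unit vector $e$ with $\wh Ae=\chi e$ and $|\chi|\ge b$. Then $e\in W^\perp$, and $e=Ae/\chi+(\wh A-A)e/\chi$. By Property II of Lemma~\ref{lem:matrix}, some $v\in V$ has
\[
\|v\|\le\frac K{\zeta b}=R\qquad\text{and}\qquad\|e-Bv\|\le\frac\delta b=\frac1R.
\]
The update subtracts $(B^\top e)(B^\top e)^\top$ from $B^\top B$. It therefore multiplies $\Phi$ by
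\[
1-e^\top B(\lambda^2I+B^\top B)^{-1}B^\top e=\min_{v'\in V}\big(\|e-Bv'\|^2+\lambda^2\|v'\|^2\big)\le R^{-2}+\lambda^2R^2=2\lambda.
\]
After $n$ updates, $\lambda^{2k}\le2^k(2\lambda)^n\le\lambda^{(3n-k)/4}$, where we used $2\le\lambda^{-1/4}$. Hence $n\le3k$.
\end{proof}

In particular, $m\le3S+1\le4S$ in every round.

\subsection{Finding a new piece}

Call a cell \emph{flat} if $\|\Pp u_c\|\le\sigma$, and \emph{steep} otherwise.

\begin{lemma}\label{lem:flat}
Suppose that $\alpha\ge\alpha_0$ and that some flat cell has $\Pr[C_c\cap\Omega]\ge\beta\alpha$. Then with probability at least $\beta^m/2$, a trial produces $\ell$ with $\score(\ell)\ge3b/4$.
\end{lemma}

\begin{proof}
With probability at least $\beta^m$, the first $m$ samples $x^{(1)},\dots,x^{(m)}$ lie in $C_c$. Conditioned on this, they are independent, and each has density at most $1/b$ relative to the Gaussian. Let $w_i=P_Wx^{(i)}$, let $d_i$ be the distance from $w_i$ to the span of the other $w_j$, and let $r_i=(\Pp u_c)\cdot x^{(i)}$.

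Given the other samples, $d_i\ge|n\cdot x^{(i)}|$ for a unit vector $n\in W$ orthogonal to their span. So $\Pr[d_i\le b/(4m)]\le1/(4m)$. Also $\E|r_i|\le\sigma/b$, so $\Pr[|r_i|>4m\sigma/b]\le1/(4m)$. With probability at least $1/2$, none of these $2m$ events occurs.

The interpolant satisfies $(\ell-P_Wu_c)\cdot w_i=r_i$ for all $i$. The $i$th vector of the basis dual to $w_1,\dots,w_m$ has norm $1/d_i$. Therefore
\[
\|\ell-u_c\|\le\sigma+\sum_i\frac{|r_i|}{d_i}\le\frac{17m^3\sigma}{b^2}\le\frac{\rho b}4 .
\]
By Claim~\ref{cla:ratio}, $\score(\ell)\ge\Pr[C_c\cap\Omega]-\|\ell-u_c\|/\rho\ge3b/4$.
\end{proof}

\subsection{Finding a new direction}

\begin{lemma}\label{lem:steep}
Suppose that $\alpha\ge\alpha_0$ and that every flat cell has $\Pr[C_c\cap\Omega]\le\beta\alpha$. Then with probability at least $\kappa(2\Gamma)^{-(m+2)}$, a trial produces $\Delta$ with $\|A(\Delta,s)\|\ge2b$ for some $s\in\{2,4,8,\dots,K\}$.
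\end{lemma}

\begin{proof}
Write $p(x)=(x_W,F(x))$. Since $e_1\in W$ and $L\subset W$, we have $x\in\Omega$ exactly when $p(x)$ lies in one of the sets
\[
O=\{(w,y):\ s_\ell\,(y-\ell\cdot w)>\tau|w\cdot e_1|\text{ for all }\ell\in L\},\qquad s_\ell\in\{-1,1\}.
\]
These sets are convex, and there are at most $2^N$ of them. Apply Lemma~\ref{lem:recurrence} with $\mathcal S$ the set of steep cells. There are at most $\Gamma$ triples consisting of a steep cell $c$, a set $O$ and a set $\Pi$. Steep cells carry at least $(1-N\beta)\alpha\ge\alpha/2$ of the mass of $\Omega$. So for some triple, the event
\[
\mathcal E=\{x\in C_c,\ p(x)\in O\cap\Pi\}\subset\Omega
\]
has probability at least $\alpha/(2\Gamma)$.

On $C_c$, the map $p$ agrees with $x\mapsto(x_W,u_c\cdot x)$, which is linear and surjective. Hence $\mathcal E$ is convex, and by Fact~\ref{fac:prekopa} the law of $p(x)$ given $\mathcal E$ has a log-concave density. All $m+2$ samples lie in $\mathcal E$ with probability at least $(2\Gamma)^{-(m+2)}$. Given this, Claim~\ref{cla:simplex} shows that with probability at least $\kappa$,
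\begin{equation}\label{eq:goodsimplex}
\Delta\subset O\cap\Pi\qquad\text{and}\qquad\nu_{c,1}(\mathbf 1_\Delta)\ge\frac{\kappa\alpha}{2\Gamma}.
\end{equation}
We assume~\eqref{eq:goodsimplex} and write $T=T_\Delta$.

We first consider the steep cells. For each $w$, the functions $T(w,\cdot)$ and $\mathbf 1_\Delta(w,\cdot)$ differ only on two intervals of length at most $\zeta$. Given $x_W$, the variable $u_c\cdot x$ is Gaussian with standard deviation more than $\sigma$. So it falls in these intervals with probability at most $\zeta/\sigma=b\le\kappa\alpha/(4\Gamma)$. Thus $\mu_1(T)\ge\kappa\alpha/(4\Gamma)$, and Lemma~\ref{lem:recurrence} provides an $s$ with
\[
|\mu_s(T)-\mu_1(T)|\ge\frac{\kappa\alpha}{8\Gamma}.
\]

Next let $c'$ be flat. The filter $T$ vanishes outside $O$, and $C_{c'}\cap\Omega$ is invariant under positive scaling. So for $1\le t\le K$,
\[
0\le\nu_{c',t}(T)\le\Pr[x_W+tz\in C_{c'}\cap\Omega]=\Pr[x_W/t+z\in C_{c'}\cap\Omega]\le t^m\beta\alpha,
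\]
where the last step uses $\omega_t\le t^m$. At each of the scales $1$ and $s$, the flat cells therefore contribute between $0$ and $NK^{4S}\beta\alpha=\kappa\alpha/(16\Gamma)$ in total. It follows that
\[
|\nu_s(T)-\nu_1(T)|\ge\frac{\kappa\alpha}{16\Gamma}\ge NK^{4S}b.
\]
By Properties I and II of Lemma~\ref{lem:matrix}, $\|A(\Delta,s)\|\ge NK^{4S}b/(S\ln K)\ge2b$.
\end{proof}

\subsection{Time and sample complexity}\label{sec:complexity}

\begin{proof}[Proof of Theorem~\ref{thm:pieces}]
As long as the estimates are accurate, Lemmas~\ref{lem:fewpieces} and~\ref{lem:fewdirections} bound the number of rounds by $N+3S+1$. In a round that does not stop, either Lemma~\ref{lem:flat} or Lemma~\ref{lem:steep} applies, and both give probability at least $\beta^{4S+2}$. A score of $3b/4$ or a matrix of norm $2b$ triggers an update, because $\delta\le b$. By the choice of $Q$, the probability that some round has no such trial is at most $1/1000$. When the procedure stops, $\alpha\le3\alpha_0$.

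There are $2^{2^{O(S)}}$ estimates in all. By Hoeffding's inequality and Property III of Lemma~\ref{lem:matrix}, $Md$ samples make all of them accurate except with probability $1/1000$. Each sample from $\Omega$ takes at most $1/\alpha_0$ draws in expectation. By Markov's inequality, a budget of $1000$ times the expected total is exceeded with probability at most $1/1000$. We abort if this budget, the bound on the number of rounds or the bound on $\dim W$ is exceeded. The time is dominated by forming and diagonalizing the matrices, and is at most $Md^3$.
\end{proof}

\section{Function Recovery}\label{sec:function}

We now prove Lemma~\ref{lem:function}. Consider the hyperplanes $(\ell-\ell')\cdot x=0$ and $(\ell-\ell')\cdot x=3\eta$, over all ordered pairs of distinct $\ell,\ell'\in L$. There are at most $2N^2$ of them, and their normals lie in $W$. Up to a null set, they divide $\R^d$ into at most $(2N^2+1)^{4S}=2^{O(S^2)}$ open convex \emph{regions}. Let $\mathcal H$ be the class of functions that equal some $\ell\cdot x$, with $\ell\in L$, on each region.

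\subsection{One linear function per region is enough}

\begin{claim}\label{cla:exists}
Some $F^*\in\mathcal H$ satisfies $\Pr[|F^*(x)-F(x)|>3N\eta]\le q_0/2$.
\end{claim}

\begin{proof}
Call $x$ \emph{bad} if $|F(x)-\ell\cdot x|\ge\eta$ for all $\ell\in L$. A bad point lies in $\Omega_L$ or has $\tau|x_1|\ge\eta$. So $\Pr[\text{bad}]\le3\alpha_0+\tau/\eta=4\alpha_0$.

Fix a region $U$. On $U$ the linear functions have a fixed order $\ell_1\cdot x<\dots<\ell_r\cdot x$. Each difference $(\ell_{j+1}-\ell_j)\cdot x$ is either below $3\eta$ throughout $U$ or above $3\eta$ throughout $U$. In the second case we call $j$ a \emph{break}. The breaks divide $L$ into groups, which we number from $0$. Define
\[
J(x)=\sum_{\text{breaks }j}\mathrm{clip}\Big(\frac{F(x)-\ell_j\cdot x}\eta-1\Big),\qquad\mathrm{clip}(u)=\min\{1,\max\{0,u\}\}.
\]
If $x\in U$ and $|F(x)-\ell_i\cdot x|<\eta$, then the $j$th term is $1$ for $j<i$ and $0$ for $j\ge i$. So $J(x)$ is the number of the group containing $\ell_i$.

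The $j$th term has nonzero gradient only where $\eta\le F(x)-\ell_j\cdot x\le2\eta$. Such points of $U$ are bad, and they belong to only one break. Since $F$ is $1$-Lipschitz and $\|\ell_j\|\le2$, Fact~\ref{fac:poincare} gives
\[
\mathrm{Var}[J\mid U]\le\frac9{\eta^2}\Pr[\text{bad}\mid U].
\]
Let $g$ be an integer nearest to $\E[J\mid U]$, and let $F^*$ equal any member of group $g$ on $U$. By Chebyshev's inequality, the conditional probability that $x$ is not bad and $J(x)\ne g$ is at most $4\,\mathrm{Var}[J\mid U]$. If $x$ is not bad and $J(x)=g$, then $|F^*(x)-F(x)|\le\eta+3(N-1)\eta$. Summing over the regions,
\[
\Pr[|F^*(x)-F(x)|>3N\eta]\le\Big(1+\frac{36}{\eta^2}\Big)4\alpha_0\le\frac{q_0}2.\qedhere
\]
\end{proof}

\subsection{Choosing the functions from samples}

\begin{proof}[Proof of Lemma~\ref{lem:function}]
Draw $O((1+\log|\mathcal H|)/q_0^2)=2^{O(S^2)}\eps^{-8}$ fresh samples. Let $\wt F\in\mathcal H$ minimize the number of samples with $|\wt F(x)-F(x)|>3N\eta$. This can be done separately in each region, and a region without samples gets an arbitrary member of $L$. By Hoeffding's inequality, with probability $0.999$ all the empirical error rates are within $q_0/4$ of the true ones. Claim~\ref{cla:exists} then gives $\Pr[|\wt F(x)-F(x)|>3N\eta]\le q_0$.

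We have $|F(x)|\le\|P_Vx\|$ and $|\wt F(x)|\le2\|P_Wx\|$. A standard Gaussian $g$ in $\R^k$ has $\E\|g\|^4=k(k+2)$, so $(\E(\wt F-F)^4)^{1/2}\le(3^{1/4}+2\cdot24^{1/4})^2S\le34S$. By the Cauchy--Schwarz inequality,
\[
\|\wt F-F\|_\gamma^2\le9N^2\eta^2+34S\sqrt{q_0}=0.7\,\eps^2.\qedhere
\]
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{A Lower Bound for Networks with Biases}\label{sec:lower}

\subsection{Overview}
A statistical query is a measurable function $q:\R^d\times\R\to[-1,1]$ together with a tolerance. The oracle may return any number within that tolerance of $\E q(x,F(x))$. To prove Theorem~\ref{thm:lower}, we build a function $g$ of one variable out of narrow tents, so that the value of $g(z)$ reveals almost nothing about the first $r$ moments of $z$. We then hide it in a random direction.

We take $r=8C$. The notation here is independent of the earlier sections, and hidden constants may depend on $r$. Let $\varphi$ be the standard normal density. Define the Hermite polynomials by $\varphi^{(j)}=(-1)^j\varphi H_j$, and let $h_j=H_j/\sqrt{j!}$. We use Cram\'er's inequality $|h_j(z)|\le1.09\,e^{z^2/4}$~\cite[22.14.17]{AS64}.

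\subsection{A one-dimensional network that matches moments}

We need an equal-weight quadrature rule, in the spirit of~\cite{SZ84}.

\begin{claim}\label{cla:nodes}
There are $n\ge1$ and distinct $z_1,\dots,z_n$ with $\sum_i\varphi(z_i)H_j(z_i)=0$ for $1\le j\le2r$.
\end{claim}

\begin{proof}
Let $\psi=(\varphi H_1,\dots,\varphi H_{2r})$. It is a Schwartz function with integral zero. By Poisson summation, $\sum_{i\in\mathbb Z}\psi(i\eta)=o(\eta)$ as $\eta\to0$. The same holds for the finite sum over $|i\eta|\le1/\eta$.

The coordinates of $\psi'$ are linearly independent. So there are distinct points $t_1,\dots,t_{2r}$ at which the vectors $\psi'(t_i)$ are linearly independent. Near $(t_1,\dots,t_{2r})$, the map $(y_1,\dots,y_{2r})\mapsto\sum_i\psi(y_i)$ has a Lipschitz local inverse. For small $\eta$ we can therefore move the $2r$ grid points nearest to the $t_i$ by $o(\eta)$ each so that the finite sum becomes zero. The points remain distinct.
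\end{proof}

Let $\theta=1/d$ and
\[
g(z)=\sum_{i=1}^n\max\{0,\theta-|z-z_i|\}.
\]
Each tent is a combination of three ReLUs with biases, so we take $S=3n$. For large $d$ the tents have disjoint supports, and $g$ is $1$-Lipschitz. For $z\sim\N(0,1)$, define $a_j(y)=\E[h_j(z)\mid g(z)=y]$.

\begin{claim}\label{cla:moments}
Uniformly over $0\le y<\theta$, we have $|a_j(y)|=O(\theta^{r+1})$ for $1\le j\le r$, and $\sup_j|a_j(y)|=O(1)$.
\end{claim}

\begin{proof}
Let $D_j(s)=\sum_i\big((\varphi h_j)(z_i+s)+(\varphi h_j)(z_i-s)\big)$. For $0<y<\theta$ we have $a_j(y)=D_j(\theta-y)/D_0(\theta-y)$, and the denominator is $\Omega(1)$. For $1\le j\le r$ and $0\le l\le r$, the $l$th derivative of $D_j$ at zero is a multiple of $\sum_i\varphi(z_i)H_{j+l}(z_i)=0$. So $D_j(s)=O(s^{r+1})$. The bound for all $j$ follows from Cram\'er's inequality.

For $y=0$, note that $\Pr[g(z)=0]\ge1/2$, and that $\E[h_j(z)\mathbf 1\{g(z)=0\}]=-\int_0^\theta D_j(s)\,\mathrm ds$ for $j\ge1$. This gives the first bound, and the Cauchy--Schwarz inequality gives the second.
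\end{proof}

\subsection{Hiding the direction}

For a unit vector $v$, let $F_v(x)=g(v\cdot x)$, and let $\mathcal D_v$ be the law of $(x,F_v(x))$. Let $\mathcal D_0$ be the product of its two marginals, which does not depend on $v$.

\begin{lemma}\label{lem:sq}
For every query $q$ and a uniformly random unit vector $v$,
\[
\E_v\Big|\E_{\mathcal D_v}q-\E_{\mathcal D_0}q\Big|=O(d^{-(r+1)/4}).
\]
\end{lemma}

\begin{proof}
Let $Q_j(y)$ be the symmetric tensor of degree-$j$ Hermite coefficients of $q(\cdot,y)$, normalized so that $\sum_j\|Q_j(y)\|_F^2=\|q(\cdot,y)\|_\gamma^2\le1$. For $0<\lambda<1$, let $q_\lambda(x,y)=\E_{x'}q(\lambda x+\sqrt{1-\lambda^2}x',y)$, where $x'$ is a standard Gaussian. Then
\[
\E_x[q_\lambda(x,y)\mid v\cdot x=z]=\sum_j\lambda^j\langle Q_j(y),v^{\otimes j}\rangle h_j(z).
\]
The series converges in $L^2$, and by Cram\'er's inequality it converges locally uniformly. We may thus integrate it against the law of $z$ given $g(z)=y$, which is finitely supported or has bounded density relative to the Gaussian. This gives
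\[
\E_{\mathcal D_v}q_\lambda-\E_{\mathcal D_0}q_\lambda=\E_y\sum_{j\ge1}\lambda^ja_j(y)\langle Q_j(y),v^{\otimes j}\rangle .
\]
The matrix $\E_v[v^{\otimes j}(v^{\otimes j})^\top]$ has Frobenius norm $m_j=(\E(v\cdot v')^{2j})^{1/2}$, where $v'$ is an independent copy of $v$. Hence $\E_v\langle Q_j,v^{\otimes j}\rangle^2\le m_j\|Q_j\|_F^2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:sq}
\E_v\Big|\E_{\mathcal D_v}q_\lambda-\E_{\mathcal D_0}q_\lambda\Big|\le\E_y\Big(\sum_{j\ge1}a_j(y)^2m_j\Big)^{1/2}.
\end{equation}
We have $m_j^2=\prod_{i=0}^{j-1}\frac{2i+1}{d+2i}\le1$. For $j>r$, the first $r+1$ factors have product $O(d^{-r-1})$. For $d\ge9$ the remaining factors are at most $\frac{2i+1}{2i+9}$, and these telescope to $O(j^{-4})$. So $\sum_{j>r}m_j=O(d^{-(r+1)/2})$. By Claim~\ref{cla:moments}, the right side of~\eqref{eq:sq} is $O(d^{-(r+1)/4})$.

Finally let $\lambda\to1$. Then $q_\lambda\to q$ in $L^2(\mathcal D_0)$, and $|q_\lambda|\le1$. Under the mixture $\E_v\mathcal D_v$, the law of $x$ given $y$ is rotation invariant and $\|x\|$ has a density. So the mixture is absolutely continuous with respect to $\mathcal D_0$. Therefore $\E_v\E_{\mathcal D_v}|q_\lambda-q|\to0$, and the bound passes to $q$.
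\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose the algorithm makes fewer than $d^C$ queries, each of tolerance more than $d^{-C}$. Fix its random choices, and answer every query with its mean under $\mathcal D_0$. The queries and the output $\wt F$ then do not depend on $v$. By Lemma~\ref{lem:sq} and Markov's inequality, these answers are all valid for $F_v$, except for a set of $v$ of measure $O(d^{2C-(r+1)/4})=o(1)$.

If $|v\cdot v'|\le1/2$, then $(v\cdot x,v'\cdot x)$ has a bounded density, so $\E[F_vF_{v'}]=O(\theta^4)$. On the other hand, $\|F_v\|_\gamma^2=\Omega(\theta^3)$. Hence $\|F_v-F_{v'}\|_\gamma=\Omega(d^{-3/2})>2\eps$. So any two directions with $\|\wt F-F_v\|_\gamma\le\eps$ have $|v\cdot v'|>1/2$, and such directions form a set of measure $o(1)$. Averaging over the random choices, the algorithm succeeds with probability $o(1)$ on a random $F_v$, against an oracle that gives these answers whenever they are valid.
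\end{proof}

\appendix
\section{Technical Proofs}\label{sec:proofs}

\subsection{Proof of Claim~\ref{cla:ratio}}
We may assume $\|u\|<\|u'\|$. Up to a null set, the event says that $(u'+u)\cdot x$ and $(u'-u)\cdot x$ have opposite signs. Its probability is the angle between $u'+u$ and $u'-u$, divided by $\pi$. Each of these vectors makes an angle of at most $\arcsin(\|u\|/\|u'\|)\le\frac\pi2\|u\|/\|u'\|$ with $u'$.\qed

\subsection{Proof of Claim~\ref{cla:projection}}
Write the polyhedron as $\{(p,\xi):Ap+B\xi\le a\}$. By Farkas' lemma, $p$ lies in the projection exactly when $\lambda^\top(Ap-a)\le0$ for all $\lambda$ in the cone $\{\lambda\in\R^r:\lambda\ge0,\ \lambda^\top B=0\}$. This cone is pointed, so it suffices to check its extreme rays. Distinct extreme rays have distinct supports, so there are at most $2^r$ of them.\qed

\subsection{Proof of Claim~\ref{cla:simplex}}
The statement is invariant under invertible affine maps, so assume mean zero and identity covariance. Consider the balls of radius $1/(100n)$ about $0,e_1/10,\dots,e_n/10$. They lie in the ball of radius $1/9$, so by Fact~\ref{fac:lv} each has mass at least $2^{-O(n^2)}$. With probability at least $2^{-O(n^3)}$, the $n+1$ samples fall in these balls in order. The edges at the first vertex are then the columns of $(I+E)/10$, where each column of $E$ has norm at most $1/(5n)$. Thus $\|E\|\le1/2$, and the simplex has volume at least $20^{-n}/n!$. It lies in the ball of radius $1/9$, so its mass is at least $2^{-8n}20^{-n}/n!$.\qed

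\section{Algorithm}

The parameters are those of Section~\ref{sec:pieces} and Lemma~\ref{lem:function}. The procedure aborts if it exceeds the bounds in Section~\ref{sec:complexity}.

\begin{algorithm}[H]
\caption{Learning an $S$-conic function}
\begin{algorithmic}[1]
\Procedure{LearnNetwork}{$S,\eps$} --- Theorem~\ref{thm:main}
  \State $(W,L)\gets\textsc{FindPieces}(S,\tau,\alpha_0)$
  \State \Return $\wt F\in\mathcal H$ minimizing the number of fresh samples with $|\wt F(x)-F(x)|>3N\eta$
\EndProcedure
\Procedure{FindPieces}{$S,\tau,\alpha_0$} --- Theorem~\ref{thm:pieces}
  \State $W\gets\mathrm{span}(e_1)$, $L\gets\emptyset$
  \While{the estimate of $\Pr[\Omega_L]$ exceeds $2\alpha_0$}
    \State $(W,L)\gets\textsc{OneRound}(W,L)$
  \EndWhile
  \State \Return $(W,L)$
\EndProcedure
\Procedure{OneRound}{$W,L$} --- Lemmas~\ref{lem:flat} and~\ref{lem:steep}
  \For{$i=1\to Q$}
    \State Draw $m+2$ samples conditioned on $\Omega_L$, where $m=\dim W$
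    \State $\ell\gets$ the vector in $W$ that interpolates the first $m$ samples
    \If{the estimate of $\score(\ell)$ is at least $b/2$} \Return $(W,L\cup\{\ell\})$
    \EndIf
    \State $\Delta\gets$ the convex hull of the $m+2$ points $(x_W,F(x))$
    \For{$s\in\{2,4,8,\dots,K\}$}
      \State $\wh A\gets$ the estimate of $A(\Delta,s)$
      \State $e\gets$ a unit eigenvector of $\wh A$ whose eigenvalue is largest in absolute value
      \If{$\|\wh A\|\ge b$} \Return $(W+\mathrm{span}(e),L)$
      \EndIf
    \EndFor
  \EndFor
  \State \textbf{abort}
\EndProcedure
\end{algorithmic}
\end{algorithm}

\end{document}
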